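# Periodic orbits of the Hénon map which cannot be obtained by pruning a horseshoe

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pruning front conjecture asserts that every Hénon map is a Smale horseshoe from which some orbits have been removed by an isotopy. We show that the conjecture is false. By iterating pieces of stable manifold, we obtain an inequality between two rotation numbers which holds for finite invariant sets of the horseshoe. We then find open sets of parameters, of both orientations and including dissipative maps, for which the Hénon map or its square has a pseudo-Anosov periodic orbit forcing this inequality to fail. The braid type of this orbit does not occur in the corresponding iterate of the horseshoe. The obstruction remains if we allow limits of prunings and collapse continua which carry no entropy.

**Contents**

1. Introduction
2. Horseshoes and Prunings
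3. Rays and Reversed Sets
4. Reversed Sets in the Hénon Family
5. Limits and Quotients

Appendix A. Computation of the Twist

## 1 Introduction

The Hénon family
$$H_{a,b}(x,y)=(a-x^2-by,\;x),\qquad b\neq0,$$
is the standard model for the creation of a horseshoe. For fixed Jacobian $b$ there is no recurrence when $a$ is very negative, while Devaney and Nitecki [DN] showed that there is a full horseshoe when $a$ is large. In this paper we ask whether the maps in between can be described as parts of that horseshoe.

In one dimension the corresponding question is answered by kneading theory. Up to semiconjugacy, a unimodal map is a full tent map with some orbits deleted. Cvitanović, Gunaratne and Procaccia [CGP] proposed a similar description of Hénon maps, in which the kneading sequence is replaced by a *pruning front*. De Carvalho [dC] realised the deletion of orbits as an isotopy, and de Carvalho and Hall [dCH1] used this theory to make precise the *pruning front conjecture*, that every Hénon map is a pruned horseshoe. Ishii [Is] proved the analogous statement for Lozi maps. For Hénon maps, it was proved by Mendoza [Me] for certain hyperbolic parameters, and by Boroński and Štimac [BS] for the strange attractors of Wang and Young.

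The Hénon family is known to differ from the unimodal one in several ways. Kan, Koçak and Yorke [KKY] showed that orbits are destroyed as well as created near homoclinic tangencies, though this does not prevent each map from being a pruned horseshoe. The work closest to ours is that of Dullin, Meiss and Sterling [DMS]. They studied the reversal of the twist at the elliptic fixed point of the area-preserving map, and found parameters with two pairs of rotational orbits of the same rotation number. The horseshoe has only one such pair [HW]. However, each of these orbits has a braid type which occurs in the horseshoe and forces no entropy, so they do not decide a conjecture which is made up to semiconjugacy.

Our aim is to show that the reversal of twist gives an obstruction which no such allowance removes. The method is taken from Collins' theory of trellises [Co]. There, the dynamics of an isotopy class is found by iterating curves, tightening them, and comparing them with finitely many pieces of invariant manifold. Collins uses this to find the orbits which a tangle must have. We use it to find collections of orbits which the horseshoe cannot have.

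In Section 2 we define prunings and state the main theorem. We give the conjecture in a weak form, which permits both limits and semiconjugacies.

In Section 3 we iterate arcs joining periodic points to the boundary of a disc. For the horseshoe we take halves of stable leaves, and find that a finite invariant set turns no faster at its outer edge than any of its points turns about the central fixed point. For a twist map whose rotation increases outwards we take radial segments, and obtain the opposite inequality.

In Section 4 we find discs of the second kind in the Hénon family, and inside them a single pseudo-Anosov orbit which forces a violation of the horseshoe inequality. In Section 5 we show that such an orbit cannot be lost by passing to limits or to quotients, which completes the proof. Two normal form calculations are given in the appendix.

Our parameters have $|b|$ close to $1$, and we do not estimate how close. Nothing is claimed for strongly dissipative maps, or about symbolic codings which ignore the embedding of orbits in the plane.

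## 2 Horseshoes and Prunings

In this section we recall the facts we need about braid types, and formulate the conjecture. Homeomorphisms of the plane are always extended to $S^2=\mathbb R^2\cup\{\infty\}$, and all isotopies fix $\infty$.

### 2.1 Braid types

**Definition 2.1 (Braid type).** Let $Q$ and $Q'$ be finite invariant sets of plane homeomorphisms $f$ and $f'$. They have the same *braid type* if there is a plane homeomorphism $h$, of either orientation, such that $h(Q)=Q'$ and $h^{-1}f'h$ is isotopic to $f$ relative to $Q$. We call $Q$ *pseudo-Anosov* if $f$ is isotopic relative to $Q\cup\{\infty\}$ to a pseudo-Anosov map $\varphi$ with these marked points. The map $\varphi$ is its *representative*.

The periodic orbits of the representative cannot be removed by isotopy [AF, Ha1]; see also [Bo2].

**Theorem 2.2 (Unremovability).** *Let $P$ be a pseudo-Anosov set of an orientation-preserving homeomorphism $f$, with representative $\varphi$. Let $R\subset\mathbb R^2\setminus P$ be finite and $\varphi$-invariant. Then there is a homeomorphism $h$, isotopic to the identity relative to $P$, such that $h(R)$ is $f$-invariant and $h^{-1}fh$ is isotopic to $\varphi$ relative to $P\cup R$.*

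We say that such a set $R$ is *forced* by $P$.

### 2.2 Horseshoes

Let $\Delta$ be the unit square with half-discs, called *caps*, attached on the left and right. Let $m$ be the reflection in its horizontal axis. Take disjoint vertical strips $V_0$ and $V_1$ in the square, with $V_0$ on the left.

**Definition 2.3 (Horseshoes).** The map $F_+$ is an orientation-preserving embedding of $\Delta$ in its interior. It is affine on each $V_i$, expanding horizontally and contracting vertically, with diagonal derivative which is positive on $V_0$ and negative on $V_1$. The images of $V_0$ and $V_1$ cross the square, and are respectively the *lower* and *upper legs*. The region between the strips is mapped into the right cap. The rest of $\Delta$ is mapped into the left cap, on which $F_+$ is a contraction. The orientation-reversing horseshoe is $F_-=mF_+$. Both maps are extended to $S^2$ so that every point other than $\infty$ eventually enters $\Delta$.

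The periodic points in the plane are a sink in the left cap, and the points with periodic codes in the symbols $0$ and $1$. Distinct coded periodic points lie on distinct vertical lines.

### 2.3 The pruning front conjecture

A *pruning* of $F$ is a homeomorphism $G$ obtained from $F$ by an isotopy supported in an open invariant set, all of whose points are wandering for $G$. A finite invariant set of $G$ lies outside this open set, and so has the same braid type for $G$ as for $F$. This is the only property of prunings which we use.

**Definition 2.4 (Subordinate map).** A plane homeomorphism is *subordinate* to $F$ if each of its finite invariant sets has the braid type of a finite invariant set of $F$. We write $\mathcal P(F)$ for the set of homeomorphisms of $S^2$ which are uniform limits of maps subordinate to $F$.

A Hénon map may have sinks and invariant circles which a symbolic model is not expected to record. We therefore allow continua without entropy to be collapsed, as in [dCP]. A continuous map is *monotone* if its fibres are connected.

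**Definition 2.5 (Map modelled on a horseshoe).** A plane homeomorphism $H$ is *modelled on* $F$ if there are $G\in\mathcal P(F)$, a homeomorphism $g$ of a compact metric space $X$, and monotone surjections $\pi,\pi':S^2\to X$ such that

1. $\pi H=g\pi$, $\ \pi'G=g\pi'$ and $\pi(\infty)=\pi'(\infty)$, and
2. each iterate of $H$ has zero entropy on every fibre of $\pi$ which it preserves.

This holds if $H$ is conjugate to a pruning of $F$, or to a limit of prunings. It also holds if the two maps become conjugate, with $\infty$ corresponding to $\infty$, after collapsing continua of zero entropy.

We put
$$I_+=\left(\tfrac9{16},\tfrac54\right),\quad k_+=1,\qquad\qquad I_-=\left(\tfrac58,\tfrac34\right),\quad k_-=2 .$$

**Theorem 2.6 (Failure of the pruning front conjecture).** *For each sign there is an open set $U_\pm\subset\{(a,b):\pm b>0\}$, containing $(a,\pm1)$ for every transcendental $a\in I_\pm$, such that the following hold for all $(a,b)\in U_\pm$, with $k=k_\pm$.*

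1. *The map $H_{a,b}^k$ has a pseudo-Anosov periodic orbit whose braid type does not occur for $F_\pm^k$.*
2. *The map $H_{a,b}$ is not modelled on $F_\pm$.*

Since the sets $U_\pm$ are open, both contain dissipative maps.

## 3 Rays and Reversed Sets

We now attach two kinds of rotation number to a finite invariant set, and compare them for horseshoes and for twist maps.

### 3.1 The boundary twist

Let $f$ preserve orientation, and let $Q$ be a finite invariant set with at least two points. Choose a closed disc $D$ with $Q$ in its interior, and isotope $f$ relative to $Q$ so that it preserves $D$. A *framing* is an orientation of $\partial D\cong\mathbb R/\mathbb Z$ together with a lift of $f|_{\partial D}$ to $\mathbb R$.

**Definition 3.1 (Ray).** A *ray* is a simple arc from a point of $Q$ to $\partial D$, with interior in $\operatorname{int}D\setminus Q$, together with a lift $t\in\mathbb R$ of its endpoint. The map $T$ replaces $t$ by $t+1$.

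Give $D\setminus Q$ a hyperbolic metric with cusps and geodesic boundary, and identify one boundary line $L$ of its universal cover with $\mathbb R$. The cover compactifies to a closed disc. A ray lifts to an arc joining $t\in L$ to a cusp, and we identify rays which reach the same cusp. This amounts to pulling them tight.

The cusps lie in the boundary interval complementary to $\overline L$, on which $T$ acts as a translation. We order this interval so that $T$ moves points forwards. Since disjoint arcs in a disc have unlinked endpoints, we have the following rule.

> $(\ast)$ If rays $\alpha,\alpha'$ are disjoint except possibly at their initial points, and their endpoints satisfy $t<t'$, then $\alpha\le\alpha'$.

A framing determines a lift of $f$ preserving $L$. This acts on rays, preserves their order and commutes with $T$.

**Definition 3.2 (Boundary twist and rotation number).** The *boundary twist* $\tau(Q)$ is the translation number of this action. That is, $\tau(Q)=\lim j_n/n$, where $\alpha$ is any ray and
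$$T^{j_n}\alpha\le f^n\alpha<T^{j_n+1}\alpha .$$
If $c\in Q$ is fixed and $x\in Q\setminus\{c\}$, the *rotation number* $\rho_c(x)$ is the translation number of $x$ in the universal cover of $D\setminus\{c\}$, for the lift of $f$ given by the framing.

The boundary twist is the fractional Dehn twist coefficient of [HKM]. Both numbers are unchanged by isotopy relative to $Q$. Changing the lift adds the same integer to both, and changing the orientation changes both signs. Hence the following property depends only on the braid type.

**Definition 3.3 (Reversed set).** The set $Q$ is *reversed* if it contains a fixed point $c$ and a point $x\ne c$ such that, for some framing,
$$0<\rho_c(x)<\tfrac12\qquad\text{and}\qquad\tau(Q)>\rho_c(x).$$

### 3.2 Rays in the horseshoe

For $F_+$, the inequality in the next proof is closely related to Hall's height invariant [Ha2] and to the outside dynamics of [dCH2]. We give a direct argument which covers both orientations.

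**Theorem 3.4 (Horseshoes have no reversed sets).** *Neither $F_+$ nor $F_-^2$ has a reversed set.*

*Proof.* Write $F_-^2=F'F_+$, where $F'=mF_+m$. The map $F'$ takes $V_0$ to its upper leg and $V_1$ to its lower leg. Let $f$ be $F_+$ or $F'F_+$, let $Q$ be a finite invariant set of $f$, and take $D=\Delta$.

To find the image of a ray under $F=F_+$ or $F'$, we continue it across the annulus $\Delta\setminus F(\Delta)$. From the outer side of a leg we continue vertically. From the inner side we run leftwards between the legs, and end on the left cap. Orient $\partial\Delta$ anticlockwise, with the lifts of the left cap at the integers, and choose the lift of $F$ which preserves each lift of this cap.

For a coded point $x$, let $d_j(x)$ and $u_j(x)$ be the downward and upward vertical rays from $x$ with endpoints in $(j,j+1)$. These are the two halves of the stable leaf through $x$, and we call $j$ their *level*. Their images are as follows, where each image ray starts at $F(x)$.

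| Map | Ray | $x\in V_0$ | $x\in V_1$ |
|---|---|---|---|
| $F_+$ | $d_j$ | $=d_j$ | $=u_j$ |
| $F_+$ | $u_j$ | $\le d_{j+1}$ | $\le d_{j+1}$ |
| $F'$ | $u_j$ | $=u_j$ | $=d_j$ |
| $F'$ | $d_j$ | $\le d_j$ | $\le d_j$ |

The equalities are the cases in which the image reaches the outer side of a leg. In the other cases it reaches the inner side, and ends on the left cap, at $j+1$ for $F_+$ and at $j$ for $F'$. It can then be pushed off the downward ray from $F(x)$, and $(\ast)$ gives the inequality. Apart from a common initial segment, the region enclosed between these two rays lies below the upper leg.

Let $c\in Q$ be a fixed point of $f$, and let $x\in Q\setminus\{c\}$. If $x$ is the sink then $\rho_c(x)$ is an integer, so we may assume that $x$ is coded.

Suppose first that $f=F_+$ and $c$ has code $\overline1$, or that $f=F'F_+$ and $c$ has code $\overline{10}$. Then the image of $c$ lies in the upper leg at every step. Start with $d_0(x)$, and at each step replace the image by the vertical ray given in the table. After $n$ iterates of $f$ we have a vertical ray $\beta_n$ from $f^n(x)$, of level $l_n$ say, with $f^n(d_0(x))\le\beta_n$. There are finitely many vertical rays up to $T$, so
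$$\tau(Q)\le\liminf l_n/n .$$

A ray determines a lift of its initial point to the universal cover of $\Delta\setminus\{c\}$. The replacements do not alter this lift, since the regions they cross miss the image of $c$. Hence $l_n/n\to\rho_c(x)$. The level increases, by one, only when an iterate of $f$ begins with an upward ray, and such an iterate ends with a downward ray. Therefore
$$0\le\rho_c(x)\le\tfrac12\qquad\text{and}\qquad\tau(Q)\le\rho_c(x).$$
No other framing puts $\rho_c(x)$ in $(0,\frac12)$, so $c$ and $x$ do not satisfy Definition 3.3. The fixed point $\overline{01}$ of $F_-^2$ is reduced to this case by conjugating with $F_-$.

For each remaining fixed point $c$ there is a ray from $c$ which is isotopic to its image relative to $c$ and the orbit of $x$. For the sink and for $\overline0$, take a ray running to the left. For the fixed point $\overline1$ of $F'F_+$, the table shows that $d_0(c)$ is invariant. In these cases $\rho_c(x)$ is an integer. ∎

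### 3.3 Rays in a twist disc

**Definition 3.5 (Twist disc).** A *twist disc* for a smooth orientation-preserving diffeomorphism $f$ is an invariant closed disc $D$, with smooth polar coordinates $(\theta,r)$, $\theta\in\mathbb R/\mathbb Z$, centred at a fixed point $c$, such that

1. $\partial D$ is a smooth graph over $\theta$ containing no periodic points, and
2. some lift $(\theta,r)\mapsto(\theta',r')$ of $f|_{D\setminus\{c\}}$ satisfies $0<\theta'-\theta<\frac12$ and $\partial\theta'/\partial r>0$.

**Lemma 3.6.** *Let $Q$ be a finite invariant subset of a twist disc, containing $c$ and two points with different rotation numbers about $c$. Then $Q$ is reversed.*

*Proof.* Use the framing given by Definition 3.5, for which all rotation numbers lie in $(0,\frac12)$. For a lift $\tilde x$ of $x\in Q\setminus\{c\}$, let $\alpha(\tilde x)$ be the outward radial ray from $x$ with endpoint $\theta(\tilde x)$.

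Along $f\alpha(\tilde x)$ the angle increases strictly, and by less than $\frac12$ in total. So this ray meets $\alpha(\tilde f\tilde x)$ only at their initial point, where they are transverse, and has the greater endpoint. These properties survive a $C^1$-small perturbation of the rays, which we make if a ray meets another point of $Q$.

By $(\ast)$ we have $f\alpha(\tilde x)\ge\alpha(\tilde f\tilde x)$, and iterating gives $\tau(Q)\ge\rho_c(x)$. Thus $\tau(Q)$ is at least the larger of the two given rotation numbers, and exceeds the smaller. ∎

## 4 Reversed Sets in the Hénon Family

A reversed set need not force any entropy, and so might be lost in a quotient. In this section we find one which is forced by a pseudo-Anosov orbit. Throughout, $b=\pm1$, the number $a\in I_\pm$ is transcendental, and $f=H_{a,b}^{k_\pm}$. Note that $f$ preserves area and orientation.

**Theorem 4.1 (Existence of a forcing orbit).** *The map $f$ has a pseudo-Anosov periodic orbit $P$ which forces a reversed set. No multiplier of $P$ equals $1$.*

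### 4.1 Twist discs and invariant circles

**Lemma 4.2.** *The map $f$ has arbitrarily small twist discs about an elliptic fixed point $c$, in coordinates for which the area form is a constant multiple of $r\,dr\wedge d\theta$.*

*Proof.* In Appendix A we find an elliptic fixed point with Birkhoff normal form
$$z\mapsto e^{i(\alpha+\kappa|z|^2)}z+O(|z|^4),\qquad \tfrac\pi2<\alpha<\tfrac{2\pi}3,\quad\kappa>0 .$$
In polar coordinates, $2\pi(\theta'-\theta)=\alpha+O(r^2)$ and $2\pi\,\partial\theta'/\partial r=2\kappa r+O(r^2)$. This gives condition 2 of Definition 3.5 near $c$. By Moser's twist theorem [SM], there are smooth invariant graphs with irrational rotation numbers arbitrarily close to $c$. ∎

**Lemma 4.3.** *No periodic orbit of $H_{a,b}$ has a multiplier which is a root of unity.*

*Proof.* Fix $n$, and let $Z$ be the set of complex $a$ for which the equations
$$x_{j+1}+bx_{j-1}=a-x_j^2,\qquad \xi_{j+1}+b\xi_{j-1}=-2x_j\xi_j\qquad(j\in\mathbb Z/n)$$
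have a solution with $\xi\neq0$. This set is constructible and defined over $\mathbb Q$.

The first equation gives $\max|x_j|\le1+\sqrt{1+|a|}$, and hence $|x_j|>1$ for all $j$ when $|a|$ is large. The second equation then fails at an index where $|\xi_j|$ is greatest. So $Z$ is bounded, and is therefore a finite set of algebraic numbers. ∎

A periodic orbit of a twist map is *Birkhoff* if $\theta$ is injective on the set of all its lifts and the lifted map preserves their order. We use two known results, due to Ushiki [Us] and to Boyland and Hall [BH].

**Theorem 4.4 (Absence of connections).** *Suppose a real-analytic diffeomorphism of $\mathbb R^2$ extends to a holomorphic automorphism of $\mathbb C^2$. Then no unstable branch of a saddle fixed point coincides with a stable branch of a saddle fixed point.*

**Theorem 4.5 (Existence of non-Birkhoff orbits).** *Consider an area-preserving monotone twist map of a closed annulus, and an irrational $\omega$ between the boundary rotation numbers. If there is no essential invariant circle with rotation number $\omega$, then for some convergent $p/q$ of $\omega$ there is a non-Birkhoff orbit of period $q$ and rotation number $p/q$.*

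Fix a twist disc $D$, and let $A$ be the annulus between $\partial D$ and the boundary of a smaller twist disc. A change of coordinates preserving radial lines makes $f|_A$ an area-preserving twist map of the standard annulus. Its boundary rotation numbers are distinct.

**Lemma 4.6.** *The annulus $A$ contains a non-Birkhoff orbit $P$ of period $q$ and rotation number $p/q$, with $p$ and $q$ coprime.*

*Proof.* Suppose there is an essential invariant circle with rational rotation number. By Birkhoff's theorem it is a Lipschitz graph. By Lemma 4.3 it contains finitely many periodic points. At each of them, the derivative of the return map preserves the cone of one-sided tangent directions to the graph, and so has a positive eigenvalue. This eigenvalue is not $1$, so the point is a saddle. The arc between two consecutive periodic points is then a saddle connection of an iterate of $f$, contrary to Theorem 4.4.

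The essential invariant circles are uniformly Lipschitz, so their rotation numbers form a closed set. Since this set contains no rationals, it omits an irrational between the boundary rotation numbers. Theorem 4.5 now applies. ∎

### 4.2 The braid type of the orbit

The next two lemmas are familiar in the theory of annulus maps [Bo1]. We include their proofs.

**Lemma 4.7.** *The set $P\cup\{c\}$ is pseudo-Anosov.*

*Proof.* By the Nielsen–Thurston classification, it suffices to exclude the reducible and finite order cases.

Suppose there is a reducing system. Those of its curves which separate $c$ from $\infty$ are nested, so each is invariant. Such a curve would split the single orbit $P$ into two non-empty invariant sets, so there are none. Any other curve bounds a disc containing $l\ge2$ points of $P$ but not $c$. This disc has period $q/l$, so the rotation number of $P$ is a multiple of $l/q$. This is impossible since $p$ and $q$ are coprime.

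Suppose the class has finite order. Then $P$ has the type of an orbit of a rigid rotation about $c$. Lift an isotopy from the identity to $f$ to the universal cover of the annulus. Over $q$ iterates, the trajectories of any two lifted points of $P$ have linking number zero.

By Moser's interpolation theorem [Mos], we may take the isotopy on $A$ to be a Hamiltonian flow for which $\partial\dot\theta/\partial r>0$. Whenever two trajectories have the same lifted angle, the outer one overtakes the inner, so all crossings have the same sign. Since $P$ is not Birkhoff, some pair has a crossing, and hence non-zero linking number. This is a contradiction. ∎

**Lemma 4.8.** *Let $\varphi$ be an orientation-preserving pseudo-Anosov map of $S^2$ fixing marked points $c$ and $\infty$. Then $\varphi$ has two unmarked periodic orbits with different rotation numbers about $c$.*

*Proof.* Take a Markov partition, and lift each rectangle to the infinite cyclic cover of $S^2\setminus\{c,\infty\}$. Each edge of the transition graph acquires an integer weight. The mean weight of a cycle which codes an unmarked orbit is the rotation number of that orbit.

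Suppose all these rotation numbers equal $\rho$. The graph is strongly connected, and only finitely many primitive cycles code marked points. By concatenating cycles, we see that every cycle has mean weight $\rho$. Every path of length $n$ therefore has weight $n\rho+O(1)$, so each iterate of a lifted rectangle crosses a bounded number of distinct lifted rectangles.

It follows that the lift of $\varphi$ to a cyclic cover of large finite degree, branched over $c$ and $\infty$, is not topologically mixing. But this lift is pseudo-Anosov. ∎

*Proof of Theorem 4.1.* Let $P$ be given by Lemma 4.6. The statement about multipliers follows from Lemma 4.3. Extend $f|_D$ radially to a plane homeomorphism $f_D$. This has no periodic points in $\mathbb R^2\setminus D$, its only fixed point in the plane is $c$, and subsets of $D$ have the same braid types for $f_D$ as for $f$.

Let $\varphi$ be the representative of $P\cup\{c\}$. By Theorem 2.2 applied to $f_D$, the only fixed points of $\varphi$ are $c$ and $\infty$, so their indices sum to $2$. A fixed point with $n$ prongs has index $1$ if the prongs are rotated, and index $1-n$ otherwise. Hence the prongs at $c$ are rotated, and there are at least two of them. We may therefore unmark $c$. Thus $P$ is itself pseudo-Anosov, with representative $\varphi$.

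Let $R$ consist of $c$ and the two orbits given by Lemma 4.8. Then $R$ is forced by $P$. By Theorem 2.2, $f_D$ has an invariant set with the braid type of $R$. This set lies in $D$, and contains $c$ and two points with different rotation numbers. It is reversed by Lemma 3.6, and hence so is $R$. ∎

## 5 Limits and Quotients

We now show that neither of the allowances made in Definition 2.5 removes the obstruction.

### 5.1 Limits

**Lemma 5.1.** *Let $P$ be a pseudo-Anosov set of an orientation-preserving homeomorphism $f$, and let $R$ be forced by $P$. If plane homeomorphisms $g_n$ converge uniformly to $f$ on $S^2$, then for large $n$ the map $g_n$ has an invariant set with the braid type of $R$.*

*Proof.* Choose homeomorphisms $h_n$, supported in discs about the points of $P$ whose radii tend to zero, such that $g_n'=h_ng_n$ agrees with $f$ on $P$. Then $g_n'\to f$, so for large $n$ these maps are isotopic relative to $P$. Let $R_n$ be the invariant set of $g_n'$ given by Theorem 2.2.

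We claim that the sets $R_n$ stay a definite distance from $P$. Otherwise, along a subsequence, there are points $x_n\in R_n$ converging to some $p\in P$. Let $N$ be a common period of $P\cup R$. A short arc from $x_n$ to $p$ and its image under $(g_n')^N$ lie in a small disc about $p$. They are therefore homotopic through paths from $x_n$ to $p$ whose interiors avoid $P\cup\{\infty\}$.

It follows that the representative $\varphi$ has a periodic homotopy class of paths from a point of $R$ to $p$. This is impossible, since one of the two transverse measures of the class is non-zero, and $\varphi$ multiplies it by a factor different from $1$.

Hence $R_n$ misses the discs supporting $h_n$ for large $n$. It is then invariant under $g_n$, with the same braid type as for $g_n'$. ∎

### 5.2 Quotients

Throughout this subsection, $P$ is a pseudo-Anosov set of an orientation-preserving homeomorphism $f$. We call the points of $\widehat P=P\cup\{\infty\}$ *marked*. There are at least four of them.

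**Lemma 5.2.** *Let $K$ be an invariant continuum, each of whose complementary components contains at most one marked point. Then $f|_K$ has positive entropy.*

*Proof.* Take a finite characteristic cover of $S^2\setminus\widehat P$ in which every peripheral loop lifts with degree at least two, and fill in the punctures. We obtain a closed surface $S$, and a lift $\hat f$ of $f$ isotopic to a pseudo-Anosov map with dilatation $\lambda>1$. The complementary components of the preimage $\widehat K$ of $K$ are discs. Since finite-to-one factor maps preserve entropy, it suffices to consider $\widehat K$.

Fix a small $\delta>0$. Cover $\widehat K$ by the least number $N_n$ of open sets whose images under $\hat f^j$ have diameter less than $\delta$ for $0\le j\le2n$, and choose a point in each set. A cycle in the nerve of this cover gives closed polygons $\gamma_0,\dots,\gamma_{2n}$, by joining the iterates of the chosen points with short geodesics. If $\delta$ is small enough, $\hat f(\gamma_j)$ is freely homotopic to $\gamma_{j+1}$.

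Every loop in $S$ can be pushed into any given neighbourhood of $\widehat K$. So some cycle, and therefore some simple cycle, gives essential polygons. These have length at most $2\delta N_n$.

One of the two transverse measures of the class of $\gamma_n$ is bounded below independently of $n$. Hence $\gamma_0$ or $\gamma_{2n}$ has length at least a constant times $\lambda^n$, and $N_n$ grows exponentially. ∎

**Lemma 5.3.** *Let $\pi$ be a monotone semiconjugacy from $f$ onto a homeomorphism, and suppose $f$ has zero entropy on every invariant fibre. Then for every fibre $K$, one component of $S^2\setminus K$ contains all but at most one of the marked points.*

*Proof.* The components of $S^2\setminus K$ are open discs, and each iterate of $K$ is equal to $K$ or disjoint from it.

Suppose a component $U$ contains at least two marked points and omits at least two. A curve running round $U$ close to its frontier gives an essential isotopy class $\gamma$, with representatives arbitrarily close to $K$. If $f^n(K)$ is disjoint from $K$, then $\gamma$ and $f^n(\gamma)$ have disjoint representatives. The same is true if $f^n(K)=K$, since $f^n(U)$ is then equal to $U$ or disjoint from it. A pseudo-Anosov class has no such curve.

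Suppose instead that every component contains at most one marked point. If $K$ and $f(K)$ were disjoint, the sphere would be covered by one complementary component of each, and would contain at most two marked points. So $K$ is invariant, which contradicts Lemma 5.2. ∎

We need the following classical facts.

- A monotone image $X$ of $S^2$ is a locally connected continuum whose true cyclic elements are $2$-spheres [Moo].
- If $\Sigma$ is one of these spheres, each component of $X\setminus\Sigma$ has a single frontier point. Collapsing the components to these points gives a monotone retraction $r_\Sigma:X\to\Sigma$ [Wh, Chapter IV].
- A monotone surjection between $2$-spheres has non-separating fibres, and is a uniform limit of homeomorphisms [Yo].
- An orientation-preserving homeomorphism of $S^2$ has a fixed point in every invariant non-separating continuum [CL].

**Theorem 5.4 (Transfer of pseudo-Anosov braid types).** *Let $\pi:S^2\to X$ be a semiconjugacy from $f$ to $g$ as in Lemma 5.3. Let $\pi':S^2\to X$ be a monotone surjective semiconjugacy from an orientation-preserving plane homeomorphism $G$ to $g$, with $\pi'(\infty)=\pi(\infty)$. Then $G$ has an invariant set with the braid type of $P$.*

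*Proof.* By Lemma 5.3, $\pi$ is injective on $\widehat P$. Writing $M=\pi(\widehat P)$, we also have:

> $(\dagger)$ For each $x\in X$, one component of $X\setminus\{x\}$ contains all but at most one point of $M$.

Choose three points of $M$, and retract the third onto the cyclic chain joining the first two [Wh, Chapter IV]. By $(\dagger)$, its image is neither one of the first two points nor a point separating them. It therefore lies in a sphere $\Sigma$ of the chain on which the three points have distinct images under $r_\Sigma$.

The retraction $r_\Sigma$ is injective on all of $M$. For suppose two points had the same image $x$. The component of $X\setminus\{x\}$ containing $\Sigma\setminus\{x\}$ would omit both, and would contain two of the three chosen points, contrary to $(\dagger)$.

No other sphere $\Sigma'$ has this property, since all points not sent by $r_\Sigma$ to the single point $r_\Sigma(\Sigma')$ have the same image under $r_{\Sigma'}$. Hence $g(\Sigma)=\Sigma$, and $r_\Sigma$ commutes with $g$.

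The maps $\psi=r_\Sigma\pi$ and $\psi'=r_\Sigma\pi'$ are monotone semiconjugacies from $f$ and $G$ onto $g|_\Sigma$. The fibres of $\psi'$ over $\psi(P)$ are disjoint non-separating continua permuted by $G$. Applying the fixed point theorem to the return maps, we find a $G$-invariant set $P'$ which $\psi'$ maps bijectively onto $\psi(P)$.

Finally, approximate $\psi$ by homeomorphisms $\psi_n$, adjusted to agree with $\psi$ on $\widehat P$. The uniform distance between $\psi_nf$ and $g\psi_n$ tends to zero, so $\psi_nf\psi_n^{-1}\to g|_\Sigma$. For large $n$ these maps are isotopic relative to $\psi(\widehat P)$. The same argument applies to $G$, $\psi'$ and $P'\cup\{\infty\}$. Hence $P$ and $P'$ have the same braid type. ∎

### 5.3 Proof of the main theorem

*Proof of Theorem 2.6.* Fix a sign, and write $F=F_\pm$ and $k=k_\pm$. Let $a_0\in I_\pm$ be transcendental. By the implicit function theorem, the orbit of Theorem 4.1 continues over a neighbourhood of $(a_0,\pm1)$, and its braid type is constant there. Let $U_\pm$ be the union of these neighbourhoods. For $(a,b)\in U_\pm$, the map $H^k_{a,b}$ then has a pseudo-Anosov orbit $P$ which forces a reversed set $R$.

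If $F^k$ had an orbit with the braid type of $P$, it would have a reversed set by Theorem 2.2. This contradicts Theorem 3.4, and proves part 1.

Suppose $H_{a,b}$ is modelled on $F$. Let $G$ be as in Definition 2.5, so that $G=\lim G_n$ with each $G_n$ subordinate to $F$. By Theorem 5.4, applied to the $k$th iterates, $G^k$ has an orbit with the braid type of $P$. By Lemma 5.1, $G_n^k$ has a reversed set for large $n$. This set lies in a finite invariant set of $G_n$, whose braid type occurs for $F$. So $F^k$ has a reversed set, again contradicting Theorem 3.4. ∎

## Appendix A. Computation of the Twist

Here we compute the normal forms used in Lemma 4.2. The values $a=\frac9{16}$ and $a=\frac58$ at which the twist vanishes are known [DMS, DGG]. We give the calculation because the sign is essential.

In both cases the multipliers are $e^{\pm i\alpha}$, with $0<\alpha<\pi$ and $-\frac12<\cos\alpha<-\frac14$. There are therefore no resonances of order at most four. By [SM] there is a real-analytic coordinate $z$, preserving area up to a constant factor, in which
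$$f=N_1+O(|z|^4),\qquad\text{where}\quad N_t(z)=e^{it(\alpha+\kappa|z|^2)}z .$$
Multiplying $z$ by a non-zero constant does not affect the sign of $\kappa$.

### A.1 The orientation-preserving case

Let $b=1$ and $C=1-\sqrt{1+a}$. The fixed point $(-C,-C)$ has $\cos\alpha=C$, and $a\in I_+$ is equivalent to $-\frac12<C<-\frac14$. The function $u=x+C$ satisfies
$$u\circ f+u\circ f^{-1}=2Cu-u^2 .$$
Scale $z$ so that $u=z+\bar z+A|z|^2+Bz^2+\bar B\bar z^2+O(|z|^3)$. The quadratic terms give
$$A=-\frac1{1-C},\qquad B=\frac1{2(1-C)(1+2C)} .$$
In the coefficient of $z^2\bar z$ the cubic terms of $u$ cancel, leaving $-2\kappa\sin\alpha=-2A-2B$. Hence
$$\kappa\sin\alpha=-\frac{1+4C}{2(1-C)(1+2C)}>0 .$$

### A.2 The orientation-reversing case

Let $b=-1$ and $s=\sqrt a$. Orbits satisfy $x_{j+1}-x_{j-1}=a-x_j^2$, and $x_j=(-1)^js$ has period two. Writing $x_{2n}=s+u_n$ and $x_{2n+1}=-s+v_n$, we obtain
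$$u_{n+1}-u_n=2sv_n-v_n^2,\qquad v_n-v_{n-1}=-2su_n-u_n^2 .$$
For $f=H^2$ this gives $\sin(\alpha/2)=s$. So $\cos\alpha=1-2a$, which lies in $(-\frac12,-\frac14)$ for $a\in I_-$.

Define functions of $z$ by $u(z)=u_0$ and $v(N_{1/2}z)=v_0$, and put $w=u-iv$. Up to terms of order four,
$$w\circ N_{1/2}-w\circ N_{-1/2}=2is\,w+\frac{1+i}4\,(w^2+\bar w^2)+\frac{i-1}2\,|w|^2 .$$
The linear part of $w$ is a multiple of $z$, so we may take $w=z+A|z|^2+Bz^2+E\bar z^2+O(|z|^3)$. With $S=\sin\alpha$, the quadratic terms give
$$A=-\frac{1+i}{4s},\qquad B=\frac{1-i}{8(S-s)},\qquad E=-\frac{1-i}{8(S+s)} .$$
The coefficient of $z^2\bar z$ gives
$$i\kappa\cos\frac\alpha2=\frac{1+i}2\,(A+\bar E)+\frac{i-1}2\,(\bar A+B).$$
Since $S^2-s^2=a(3-4a)$, we conclude that
$$\kappa\cos\frac\alpha2=-\frac1{2s}+\frac{s}{4(S^2-s^2)}=\frac{8a-5}{4\sqrt a\,(3-4a)}>0 .$$
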